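# De Finetti theorems without commutation relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all infinite arrays of tracial noncommutative random variables, of any order, whose distribution is invariant under one of the classical easy groups $O,B,S,H$. No commutation relations and no quantum symmetries are assumed. The arrays are built from Gaussian variables deformed by an operator-valued solution of the Yang–Baxter equation. Rotatable arrays are sums of multiple Wiener–Itô integrals, which extends Kallenberg's theorem. Exchangeable arrays are functions of Gaussian variables attached to single indices. Both statements come from a structure theorem for arbitrary continuous trace-preserving actions of the infinite orthogonal group.

## Introduction

The classical theory of distributional symmetries rests on a few representation theorems. Exchangeable sequences are described by de Finetti's theorem and rotatable sequences by Freedman's. Exchangeable arrays are described by the theorem of Aldous [1] and Hoover. Rotatable arrays are described by the theorem of Kallenberg [13], who expressed them through multiple Wiener–Itô integrals of Gaussian tensors. All of these can be found in [14].

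For noncommuting variables, representation theorems have required either more symmetry or some commutativity. Köstler and Speicher [16] and Curran [8] obtained freeness with amalgamation from invariance under $S_n^+$ and $O_n^+$. Banica, Curran and Speicher [2] treated ten easy quantum groups at once, and asked whether Aldous's results on arrays extend to their setting. For the classical groups $O_n,B_n,S_n,H_n$, their theorem assumes that the variables commute. Matrices invariant under free quantum groups were then studied in [9], and a Freedman theorem for the canonical commutation relations was proved in [7].

Much less is known under classical invariance alone. Köstler [15] showed that exchangeable sequences are conditionally independent in the sense of commuting squares, a property which does not determine the mixed moments. Bożejko and Speicher [5] and Guţă and Maassen [11] encoded rotatable sequences by positive definite functions on the set of all pair partitions. Large families of examples were constructed in [4, 12, 17].

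We show that a single construction accounts for all invariant arrays. Its input, called a *datum*, consists of:

- a tracial von Neumann algebra $\mathcal B$;
- $\mathcal B$-bimodules $K_1,K_2,\dots$, with an action of $S_n$ on $K_n$;
- a self-adjoint contraction $T$ on $K\otimes_{\mathcal B}K$, where $K=\bigoplus K_n$, which satisfies the Yang–Baxter equation and a cyclic symmetry.

Its output is a tracial von Neumann algebra $\Gamma$, called a *Gaussian system*, with an action of the orthogonal group of $\mathcal H=\ell^2(\mathbb N,\mathbb R)$. The algebra $\Gamma$ is generated by $\mathcal B$ and by Gaussian tensors $s_\xi(h_1,\dots,h_n)$, $\xi\in K_n$. The underlying Fock space is that of Bożejko and Speicher [4], in the operator-valued form of Kumar and Wirth [17].

We extend an array multilinearly, so that $x_{i_1\dots i_d}=x(e_{i_1},\dots,e_{i_d})$.

**Theorem 1.** *Let $x$ be an infinite array of order $d$ in a tracial W\*-probability space, and let $G$ be one of $O,B,S,H$. Then $x$ is $G$-invariant if and only if it has the distribution of an array of the following form in some Gaussian system.*

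1. *Continuous case.*

   (a) *If $G=O$, then*
   $$x(h_1,\dots,h_d)=\sum_{I\subset[d]}\ \sum_{\pi\in P_2([d]\setminus I)}\ \sum_{\nu\in P(I)}\delta_\pi(h)\,f_{\pi,\nu}(h_I).$$
   *Here $\delta_\pi(h)=\prod_{\{a,b\}\in\pi}\langle h_a,h_b\rangle$, and $f_{\pi,\nu}(h_I)$ is a multiple Wiener–Itô integral with one Gaussian tensor for each block of $\nu$.*

   (b) *If $G=B$, the same formula holds, but $\pi$ may also have singletons. A singleton $\{a\}$ contributes the sum of the coordinates of $h_a$ to $\delta_\pi(h)$.*

2. *Discrete case. Here $K=K_1$.*

   (a) *If $G=S$, then*
   $$x_{i_1\dots i_d}=F_{\ker\mathbf i}(j_1,\dots,j_r),$$
   *where $j_1,\dots,j_r$ are the distinct entries of $\mathbf i$ in order of appearance. For $\pi\in P(d)$ with $r$ blocks, $F_\pi$ belongs to the algebra generated by $\mathcal B$ and the variables $s_\xi(e_1),\dots,s_\xi(e_r)$, and $F_\pi(j_1,\dots,j_r)$ is its image under the substitution $e_a\mapsto e_{j_a}$.*

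   (b) *If $G=H$, the same holds, and $F_\pi$ is even or odd in $e_a$ according to the size of the $a$-th block of $\pi$.*

Square-integrable entries are allowed as well. Theorem 1 follows from two results about group actions, in which no generators are specified. Let $\mathcal H_-$ be a second copy of $\mathcal H$.

**Theorem 2.** *Let $O(\mathcal H_-\oplus\mathcal H)$ act continuously on a tracial von Neumann algebra $M$. Then the restriction of the action to $O(\mathcal H)$ is conjugate to a Gaussian system, whose datum is unique up to isomorphism.*

*Consequently, every continuous action of $O(\mathcal H)$ is conjugate to the subalgebra of a Gaussian system fixed by a group of automorphisms of the datum.*

**Theorem 3.** *Every continuous action of the group of permutations, or of signed permutations, of $\mathbb N$ on a tracial von Neumann algebra embeds equivariantly in a Gaussian system with $K=K_1$.*

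The Yang–Baxter equation is thus a consequence of rotational symmetry. Within the class of twisted Fock spaces, Correa da Silva and Lechner [6] had related this equation and the cyclic symmetry to the vacuum being separating. In Theorem 2 no Fock space is given in advance. Theorem 3 has no commutative counterpart, since the Aldous–Hoover representation needs separate variables for pairs, triples and so on.

We now indicate the method. As in Aldous's proof for exchangeable arrays, we condition on infinitely many auxiliary coordinates, here those of $\mathcal H_-$. The main lemma says that in a mixed moment, all coordinates outside a chosen finite set can be absorbed into $\mathcal H_-$. We apply it to *primitive* tensors, those orthogonal to all products of tensors of lower order.

- Applied to one primitive, the lemma shows that primitives can only be contracted in pairs.
- Applied to two primitives, it shows that a crossing of two pairs is computed by a fixed operator $T$. The two ways of undoing a triple crossing then give the Yang–Baxter equation.

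An $L^p$ estimate shows that the primitives generate $M$. The outcome resembles the shift theorem for $GL_\infty$-varieties in [3]. For Theorem 3, we extend an action of permutations to an action of rotations by a central limit construction.

Section 1 fixes notation. Section 2 constructs Gaussian systems and proves the easy direction of Theorem 1. Section 3 contains the $L^p$ estimate and the absorption lemma. Rotations are treated in Section 4 and permutations in Section 5. Section 6 discusses limitations and open questions.

## 1. Background and notation

### Noncommutative probability

A tracial von Neumann algebra $M$ comes with a faithful normal tracial state $\tau$. All actions and embeddings preserve the trace. We put $\langle x,y\rangle=\tau(x^*y)$, and write $L^\omega(M)=\bigcap_{p<\infty}L^p(M)$, which is a $*$-algebra. If a sequence is bounded in every $L^p$ and converges in $L^2$, in norm or weakly, then it does so in every $L^p$.

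**Lemma 1.1.** *Let $\mathcal A$ be a unital $*$-algebra generated by a tracial von Neumann algebra $\mathcal B$ and self-adjoint elements $x_j$. Let $\tau$ be a tracial state on $\mathcal A$, extending that of $\mathcal B$, such that*
$$|\tau(b_0x_{j_1}b_1\cdots x_{j_k}b_k)|\le k^{k/2}\prod_a C_{j_a}\prod_a\|b_a\|.\tag{1}$$
*Then there are a tracial von Neumann algebra $N\supset\mathcal B$ and a trace-preserving $*$-homomorphism $\mathcal A\to L^\omega(N)$ over $\mathcal B$, such that $\mathcal B$ and the unitaries $e^{itx_j}$ generate $N$. They are unique up to isomorphism, and the image of $\mathcal A$ is dense in $L^2(N)$.*

*Proof.* In the GNS space, with cyclic vector $\Omega$, consider for $w\in\mathcal A$ the series
$$\sum_{k_1,\dots,k_r}\ \prod_a\frac{(it_a)^{k_a}}{k_a!}\ b_0x_{j_1}^{k_1}b_1\cdots x_{j_r}^{k_r}b_r\,w\Omega .$$
By (1), the norms of the terms of total degree $k$ add up to at most $C^{k+1}k^{k/2}/k!$. So the series converges absolutely. By Nelson's theorem the $x_j$ are essentially self-adjoint, and the sum is $b_0e^{it_1x_{j_1}}b_1\cdots e^{it_rx_{j_r}}b_rw\Omega$.

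Hence $\Omega$ is a trace vector for the algebra $N$ generated by $\mathcal B$ and these unitaries. Differentiating at $t=0$ shows that $\Omega$ is cyclic, so the trace is faithful.

In this algebra, and in any other algebra as in the statement, $\|x_j\|_p=O(\sqrt p)$. The exponential series therefore converge absolutely in every $L^p$. Comparing Taylor coefficients gives the homomorphism. The same expansions show that polynomials are dense, and that their traces determine those of products of the generators of $N$. $\square$

### Easy groups

We write $[d]=\{1,\dots,d\}$. As in [2], $P$, $P_2$ and $P_b$ denote all partitions, pairings, and partitions with blocks of size at most two. The partition $\ker\mathbf i$ records the coincidences among the entries of $\mathbf i$. The groups $O_n,B_n,S_n,H_n$ consist of the orthogonal, orthogonal bistochastic, permutation and signed permutation matrices.

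Easiness of $O_n$ and $B_n$ says that their invariant multilinear forms are spanned by the $\delta_\pi$, for $\pi$ in $P_2$ and $P_b$ respectively. These forms are linearly independent for large $n$. In particular, an $O(\mathcal H)$-invariant multilinear form is
$$F=\sum_{\pi\in P_2}c_\pi\delta_\pi,\qquad c_\pi=F(e_{i_1},e_{i_2},\dots)\ \text{ whenever }\ker\mathbf i=\pi.\tag{2}$$

Let $\overline G$ be the closure of $\bigcup G_n$ in $O(\mathcal H)$, for the strong topology. For $G=S,H$ it consists of all permutations, respectively all signed permutations. For $G=O,B$ it is $O(\mathcal H)$. Indeed, $B_n$ is the orthogonal group of the vectors in $\mathbb R^n$ with sum zero, and these subspaces have dense union.

A bounded array generating $M$ is *$G$-invariant* if its $*$-moments are unchanged on replacing $x(h)$ by $x(gh_1,\dots,gh_d)$, for all $g\in\bigcup G_n$. We then have automorphisms $\alpha_g$ of $M$ with
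$$\alpha_g\,x(h_1,\dots,h_d)=x(gh_1,\dots,gh_d).\tag{3}$$

As $g\to1$ strongly, $\|x(gh)-x(h)\|_2\to0$. This is obvious for $S,H$. For $O,B$ it follows by expanding $\tau(x(h)^*x(h'))$ in the $\delta_\pi$. Thus $\alpha_g\to\mathrm{id}$ pointwise in $\|\cdot\|_2$. If $g_m\to g\in\overline G$, then $\alpha_{g_m}$ and $\alpha_{g_m}^{-1}$ are pointwise Cauchy. So $\alpha$ extends to a continuous action of $\overline G$.

More generally, we call an array in $L^2(M)$ $G$-invariant if (3) holds, for $g\in\bigcup G_n$, for some continuous action of $\overline G$. Two arrays have the same distribution if an isomorphism of the tracial algebras they generate carries one to the other.

### Bimodules

Bimodules are normal Hilbert $\mathcal B$-bimodules, and their tensor products are taken over $\mathcal B$. A vector $\xi$ is *bounded* if $b\mapsto\xi b$ and $b\mapsto b\xi$ are bounded on $L^2(\mathcal B)$. We denote the larger of the two norms by $\|\xi\|_{\mathcal B}$. It bounds the operators
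$$\ell_\xi\Xi=\xi\otimes\Xi,\qquad r_\xi\Xi=\Xi\otimes\xi.$$
Bounded vectors are dense. Elementary tensors with entries in dense sets of bounded vectors are total in a tensor product.

## 2. Gaussian systems

**Definition 2.1.** A *twist* over $\mathcal B$ is a bimodule $K$ with two further structures. The first is an antiunitary involution $\xi\mapsto\bar\xi$ satisfying $\overline{b\xi c}=c^*\bar\xi b^*$. The second is a self-adjoint bimodule contraction $T$ of $K\otimes K$ such that:

1. $T_1T_2T_1=T_2T_1T_2$ on $K^{\otimes3}$, where $T_j$ acts on the legs $j,j+1$.
2. The form $\theta(\xi_1,\xi_2,\xi_3,\xi_4)=\langle\bar\xi_2\otimes\bar\xi_1,T(\xi_3\otimes\xi_4)\rangle$ on bounded vectors is invariant under cyclic permutations.

We recall the construction of [4, 17]. On $K^{\otimes k}$ let $Q_k=\sum_{\sigma\in S_k}T_\sigma$, where $T_\sigma$ is the product of the $T_j$ along a reduced word for $\sigma$. By [4, Section 2], this sum is positive for any self-adjoint contractions satisfying the braid relations.

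Equip the algebraic sum $L^2(\mathcal B)\oplus K\oplus K^{\otimes2}\oplus\cdots$ with the form $\bigoplus\langle\cdot,Q_k\,\cdot\rangle$ and divide out the null vectors. The completion is the Fock space, with vacuum $\Omega=1\in L^2(\mathcal B)$. The coset decompositions of $S_k$ show that the adjoints of $\ell_\xi$ and $r_\xi$ for this form are given on $K^{\otimes k}$ by
$$a_\xi=\ell_\xi^*(1+T_1+\dots+T_1\cdots T_{k-1}),\qquad a'_\xi=r_\xi^*(1+T_{k-1}+\dots+T_{k-1}\cdots T_1).$$
Here the stars refer to the undeformed inner product.

For bounded $\xi$ put $s(\xi)=\ell_\xi+a_{\bar\xi}$. Then $s(\xi)^*=s(\bar\xi)$ and $s(b\xi c)=bs(\xi)c$. Expanding a product gives
$$\langle\Omega,s(\xi_1)\cdots s(\xi_k)\Omega\rangle=\sum_{p\in P_2(k)}w_p(\xi_1,\dots,\xi_k),\tag{4}$$
where $w_p$ is computed as follows. Start from $\Omega$ and read the positions $a=k,\dots,1$.

- If $a$ is the right end of a pair, apply $\ell_{\xi_a}$.
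- If $a$ is the left end of a pair, and the leg created by its partner is now in place $j$, apply $\ell_{\bar\xi_a}^*T_1\cdots T_{j-1}$.

Finally take the inner product with $\Omega$. In particular, $|w_p|\le\prod\|\xi_a\|_{\mathcal B}$.

The next fact is known in this context [4, 6, 17]. We include a proof for completeness.

**Proposition 2.2.** *The vacuum state is a trace on the algebra generated by $\mathcal B$ and the $s(\xi)$.*

*Proof.* Put $s'(\eta)=r_\eta+a'_{\bar\eta}$. Left and right creation operators commute, and so do their adjoints. Hence on $K^{\otimes k}$,
$$[s(\xi),s'(\eta)]=\ell_{\bar\xi}^*\,T_1\cdots T_k\,r_\eta-r_{\bar\eta}^*\,T_k\cdots T_1\,\ell_\xi .$$
For $k=0$ this vanishes by the properties of the involution.

For $k\ge1$, take the undeformed matrix coefficient between tensors $\zeta'_1\otimes\dots\otimes\zeta'_k$ and $\zeta_1\otimes\dots\otimes\zeta_k$ of bounded vectors. It equals
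$$\langle\bar\xi,X_1\cdots X_k\eta\rangle-\langle\bar\eta,Y_k\cdots Y_1\xi\rangle,\qquad X_j=r_{\zeta'_j}^*T\ell_{\zeta_j},\quad Y_j=\ell_{\zeta'_j}^*Tr_{\zeta_j}.$$
The identity $\theta(\bar\zeta'_j,\xi,\zeta_j,\eta)=\theta(\eta,\bar\zeta'_j,\xi,\zeta_j)$ says that $Y_j$ is the transpose of $X_j$ for the symmetric bilinear form $\langle\bar\xi,\eta\rangle$. So the commutator vanishes.

Thus the algebra commutes with the $s'(\eta)$ and with the right action of $\mathcal B$. For $y$ in the algebra, $s(\xi)\Omega=s'(\xi)\Omega$ gives
$$\langle\Omega,ys(\xi)\Omega\rangle=\langle s'(\bar\xi)\Omega,y\Omega\rangle=\langle\Omega,s(\xi)y\Omega\rangle.$$
The same argument applies to elements of $\mathcal B$. $\square$

By (4) and Lemma 1.1 we obtain a tracial von Neumann algebra whose $L^2$ space is the Fock space. It is generated by $\mathcal B$ and the $s(\xi)$ for $\xi$ in any total self-conjugate set of bounded vectors. Indeed, polynomials in these fields are dense in the Fock space, by induction on the number of legs.

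**Definition 2.3.** A *datum* is a twist with a decomposition $K=\bigoplus_{n\ge1}K_n$ into self-conjugate sub-bimodules, and a unitary action of $S_n$ on each $K_n$ commuting with $\mathcal B$ and with the involution. We require that $T$ maps $K_m\otimes K_n$ to $K_n\otimes K_m$, and that $T(\sigma\otimes\sigma')=(\sigma'\otimes\sigma)T$.

Let $S_n$ act on $\mathcal H^{\otimes n}$ by moving the leg $j$ to the place $\sigma(j)$. The bimodule
$$K(\mathcal H)=\bigoplus_{n\ge1}\big(K_n\otimes\mathcal H_{\mathbb C}^{\otimes n}\big)^{S_n}$$
is again a twist, for the operator $T\otimes\mathrm{flip}$. Its von Neumann algebra $\Gamma$ is the *Gaussian system* of the datum. The group $O(\mathcal H)$ acts on $K(\mathcal H)$ preserving the twist. Hence it acts continuously on $\Gamma$, with fixed algebra $\mathcal B$.

For bounded $\xi\in K_n$ and $h=h_1\otimes\dots\otimes h_n$, put
$$\xi[h]=\frac1{\sqrt{n!}}\sum_{\sigma\in S_n}\sigma\xi\otimes\sigma h,\qquad s_\xi(h)=s(\xi[h]).$$
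The weight $w_p$ is unchanged when the same permutation is applied to both members of a pair. So for $\xi_a\in K_{n_a}$, formula (4) becomes
$$\tau\big(s_{\xi_1}(h^1)\cdots s_{\xi_k}(h^k)\big)=\sum_{p,\sigma}w_p(\sigma_1\xi_1,\dots,\sigma_k\xi_k)\prod_{\{a,b\}\in p}\langle\sigma_ah^a,\sigma_bh^b\rangle.\tag{5}$$
Here $p$ runs over the pairings with $n_a=n_b$ on each pair, and $\sigma_a\in S_{n_a}$, with $\sigma_a=1$ at the left end of each pair.

**Example 2.4.**

1. For $\mathcal B=K=K_1=\mathbb C$ and $T=q\in[-1,1]$, we get the $q$-Gaussian sequence.
2. For $T=0$ we get operator-valued semicircular families, as in the $O^+$ case of [2].
3. Let $\mathcal B=\mathbb C$ and $K=K_1=\mathbb C^2$, with $T(\xi_a\otimes\xi_b)=(-1)^{a+b}\xi_b\otimes\xi_a$ on the standard basis. Then $s_{\xi_1+\xi_2}(e_i)$ is the half-independent Rayleigh sequence of [2].
4. For $\mathcal B=\mathbb C$, $K=K_n=\mathbb C[S_n]$ and $T$ the flip, we get a tensor with independent Gaussian entries.

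**Definition 2.5.** Let $I\subset\mathbb N$ be finite and $\nu\in P(I)$. For a block $V$, let $e_V$ be the tensor product of the $e_i$, $i\in V$, in increasing order. Let $\mathcal F_\nu$ be the closed span of the vectors
$$s_{\xi_1}(e_{V_1})\cdots s_{\xi_k}(e_{V_k})\Omega=\xi_1[e_{V_1}]\otimes\dots\otimes\xi_k[e_{V_k}],$$
where $V_1,\dots,V_k$ are the blocks of $\nu$ in any order. We put $\mathcal F_\emptyset=L^2(\mathcal B)$. The *multiple Wiener–Itô integral* $f(h_I)$ of $f\in\mathcal F_\nu$ is obtained by replacing each $e_i$ by $h_i$ on the right-hand side.

This substitution is bounded. Indeed, a contraction of $\mathcal H$ acts on $K(\mathcal H)^{\otimes k}$ as a contraction commuting with $Q_k$.

The arrays listed in Theorem 1 satisfy (3) by construction. This proves the "if" part of that theorem.

## 3. Chaos estimates

We use the theorem of Kirillov and Olshanski: *every strongly continuous unitary representation of $O(\mathcal H)$ is contained in a direct sum of copies of the representations $\mathcal H_{\mathbb C}^{\otimes n}$, $n\ge0$.* See [18, Theorem 3.17], which treats a strongly dense subgroup.

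Let $\alpha$ be a continuous action of $O(\mathcal H)$ on $M$, with fixed algebra $\mathcal B$. Orthogonal operators are weakly dense among the contractions of $\mathcal H$, and $A\mapsto A^{\otimes n}$ is weakly continuous on contractions. So $\alpha$ extends to a weakly continuous $*$-representation $A\mapsto\alpha_A$ of the semigroup of contractions on $L^2(M)$. As a weak limit of automorphisms, $\alpha_A$ preserves adjoints, is $\mathcal B$-bimodular, and is contractive on $L^p$ for $p\ge2$.

The following facts are checked directly on tensor powers.

**Independence.** For finite $I\subset\mathbb N$, let $P_I$ be the projection onto $\mathbb R^I$. Then $E_I=\alpha_{P_I}$ is the conditional expectation onto the algebra $M_I$ fixed by $O(\mathcal H\ominus\mathbb R^I)$. We write $E=E_\emptyset$. Since $E_IE_J=E_{I\cap J}$, for disjoint $I,J$ we have
$$\tau(ayc)=\tau(aE(y)c)\qquad\big(y\in L^\omega(M_I),\ a,c\in L^\omega(M_J)\big).\tag{6}$$

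**Multilinear chaos.** Let
$$C_I=\Big\{\xi\in L^2(M):\ \alpha_{\operatorname{diag}(t)}\xi=\prod_{i\in I}t_i\cdot\xi\ \text{ for all }t\in[-1,1]^{\mathbb N}\Big\},\qquad\mathcal C_I=C_I\cap L^\omega(M).$$
We write $C_n=C_{[n]}$, and let $S_n$ act on it through $\alpha$. For $\xi\in C_I$, the vector $\alpha_A\xi$ depends only on the vectors $h_i=Ae_i$, $i\in I$, and does so multilinearly. We denote it by $\xi(h)$, and extend to all $h$ by scaling. The vectors $\xi(h)$ are total in $L^2(M)$. They lie in $L^\omega(M)$ when $\xi$ does.

**Lemma 3.1.** *If an array in $L^2(M)$ satisfies (3) for $G=O$, then*
$$x(h)=\sum_{I\subset[d]}\ \sum_{\pi\in P_2([d]\setminus I)}\delta_\pi(h)\,f_{I,\pi}(h_I),\qquad f_{I,\pi}\in C_I .$$
*The same holds for $G=B$ with $P_b$ in place of $P_2$. Moreover, $\mathcal C_I\mathcal C_J\subset\mathcal C_{I\cup J}$ for disjoint $I,J$.*

*Proof.* We may assume that $x$ takes values in $\bigoplus_n\mathcal H^{\otimes n}\otimes Z_n$, with multiplicity spaces $Z_n$. The $Z_n$-valued form $\langle k_1\otimes\dots\otimes k_n,x(h)\rangle$ is invariant, so it is a combination of the $\delta_\pi$.

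This form tends to zero if we put $k_a=e_j$, or $k_a=k_b=e_j$, and let $j\to\infty$. By linear independence, no partition that occurs has a singleton or a pair among the slots $k_a$. So each $k_a$ is paired with some $h_b$, which gives the formula.

For the last assertion, apply the formula to $\xi(h)\eta(h')$ and evaluate at distinct basis vectors. $\square$

The next proof follows Pisier's argument in [19].

**Proposition 3.2.** *The space $\mathcal C_I$ is dense in $C_I$.*

*Proof.* Let $\Pi_n$ be the projection onto the part of $L^2(M)$ of tensor degree $n$, and put $U_z=\sum_ne^{-nz}\Pi_n$. This is a contraction of $L^2$ for $\operatorname{Re}z\ge0$. For $z>0$ it equals $\alpha_{e^{-z}1}$, and is a contraction of every $L^q$, $q\ge2$.

Fix $2\le p<\infty$. By Stein's interpolation theorem, $U_z$ is a contraction of $L^p$ for $z$ in some sector around the positive axis. For large $t$ this sector contains the segment $t+i[-\pi,\pi]$. Hence
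$$\Pi_n=\frac{e^{nt}}{2\pi}\int_{-\pi}^{\pi}e^{ins}U_{t+is}\,ds$$
is bounded on $L^p$.

The projection onto $C_I$ is $\Pi_{|I|}\prod_{i\in I}\frac12(1-\alpha_{\varepsilon_i})$, where $\varepsilon_i$ changes the sign of $e_i$. It therefore maps $M$ into $\mathcal C_I$. $\square$

**Lemma 3.3** (Absorption). *Suppose that $\alpha$ extends to a continuous action of $O(\mathcal H_-\oplus\mathcal H)$. Let $\zeta\in L^2(M_I)$ and $\xi_a\in\mathcal C_{I_a}$ for $1\le a\le k$. Then there are $\xi_a^m\in\mathcal C_{I_a\cap I}$, with $\xi_a^m=\xi_a$ whenever $I_a\subset I$, such that*
$$\langle\zeta,\xi_1\cdots\xi_k\rangle=\lim_{m\to\infty}\langle\zeta,\xi_1^m\cdots\xi_k^m\rangle .$$

*Proof.* The larger action also extends to contractions, and a contraction $A$ of $\mathcal H$ acts as $1\oplus A$. Let $(e_r^-)$ be a basis of $\mathcal H_-$, and put $J=\bigcup I_a\setminus I$.

Choose a permutation $g_m$ of the basis of $\mathcal H_-\oplus\mathcal H$ which fixes $e_1^-,\dots,e_m^-$ and the $e_i$ with $i\in I$, and which maps $\{e_r^-\}_r\cup\{e_j\}_{j\in J}$ onto $\{e_r^-\}_r$. The diagonal operator $g_m^{-1}(1\oplus\operatorname{diag}(t))g_m$ equals $1$ on $\mathcal H_-\oplus\mathbb R^J$, and equals $t_i$ on $e_i$ for $i\in I$. Hence $\alpha_{g_m}\xi_a\in\mathcal C_{I_a\cap I}$.

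We have $g_m(1\oplus P_I)\to1\oplus P_I$ strongly. So for $y\in L^2(M_I)$ we get $\alpha_{g_m}y\to y$ weakly, hence in norm. If $y\in L^\omega$, the convergence holds in every $L^p$.

Now apply $\alpha_{g_m}$ to all the entries of $\langle\zeta,\xi_1\cdots\xi_k\rangle$, which does not change its value. Then replace $\alpha_{g_m}\zeta$ by $\zeta$, and $\alpha_{g_m}\xi_a$ by $\xi_a$ whenever $I_a\subset I$. By Hölder's inequality the error tends to zero. $\square$

## 4. Rotatable arrays

Let $M$ be as in Theorem 2. For nonempty $I$, let $D_I\subset C_I$ be the closed span of the products $\mathcal C_{I'}\mathcal C_{I''}$, over all splittings of $I$ into two nonempty sets. We call the elements of $\mathcal C_I\cap D_I^\perp$ *primitive*, and denote their closure by $K_I$. This is a $\mathcal B$-bimodule, with involution $\bar\xi=\xi^*$.

Let $\mathcal K_I$ consist of the primitives $\xi$ for which $E(\xi^*\xi)$ and $E(\xi\xi^*)$ are bounded. These are bounded vectors. They are dense in $K_I$, as one sees by multiplying a primitive on both sides by spectral projections of these two operators.

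We write $K_n=K_{[n]}$ and $\mathcal K_n=\mathcal K_{[n]}$. An enumeration $\mathbf i$ of $I$ identifies $K_{|I|}$ with $K_I$, by $\xi\mapsto\xi(e_{\mathbf i})$.

**Lemma 4.1.** *Let $\zeta\in\mathcal K_n$ and $\xi_a\in\mathcal C_{n_a}$, with $n_a\ge0$. In the expansion (2) of the form*
$$\tau\big(\zeta(h^0)\,\xi_1(h^1)\cdots\xi_k(h^k)\big),$$
*we have $c_\pi=0$ unless $\pi$ pairs all the slots of $\zeta$ with slots of one and the same $\xi_a$.*

*Proof.* Evaluate the form at basis vectors with kernel $\pi$.

Suppose first that $\pi$ pairs two slots of the same factor, and let their common index tend to infinity. That factor runs through an orthogonal sequence with constant $L^p$ norms, so it tends weakly to zero. The other factors and $c_\pi$ do not change. Thus $c_\pi=0$.

Otherwise the factors lie in $\mathcal K_I$ and in spaces $\mathcal C_{I_a}$, and the sets $I_a\cap I$ are disjoint with union $I$. If at least two of them are nonempty, the products given by Lemma 3.3 lie in $D_I$. They are then orthogonal to the adjoint of the first factor, so again $c_\pi=0$. $\square$

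Now let $\xi_a\in\mathcal K_{n_a}$ for all $a$. By traciality, Lemma 4.1 applies to every factor. A contributing $\pi$ therefore consists of a pairing $p$ of the factors, together with a bijection between the slots of the two members of each pair.

It follows that $\tau(\xi_1(h^1)\cdots\xi_k(h^k))$ is given by the right-hand side of (5), with $w_p$ replaced by
$$m_p(\xi_1,\dots,\xi_k)=\tau\big(\xi_1(e_{\mathbf i^1})\cdots\xi_k(e_{\mathbf i^k})\big).\tag{7}$$
Here the two members of a pair carry the same tuple of distinct indices, and different pairs carry disjoint tuples. It remains to compute $m_p$.

For disjoint sets $I_1,\dots,I_k$, repeated use of (6) shows that multiplication extends to an isometric bimodule map
$$V=V_{I_1,\dots,I_k}:K_{I_1}\otimes\dots\otimes K_{I_k}\to L^2(M).$$
Define
$$T=V_{J,I}^*V_{I,J}:K_I\otimes K_J\to K_J\otimes K_I .$$
Permutations of the basis act by automorphisms. So the resulting map $K_m\otimes K_n\to K_n\otimes K_m$ does not depend on $I,J$ or on their enumerations. We obtain a self-adjoint bimodule contraction of $K\otimes K$, where $K=\bigoplus K_n$, with the equivariance required in Definition 2.3.

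**Lemma 4.2** (Exchange). *Let $I_1,\dots,I_k$ be disjoint, let $\Xi\in K_{I_1}\otimes\dots\otimes K_{I_k}$, and put $I=I_j\cup I_{j+1}$. Let*
$$y=y_0\,\xi'\,y_1\,\eta'\,y_2,\qquad\xi'\in\mathcal K_{I_j},\quad\eta'\in\mathcal K_{I_{j+1}},$$
*where $y_0,y_1,y_2$ are products of elements of spaces $\mathcal C_J$ with $J\cap I=\emptyset$. Then*
$$\tau(y\,V\Xi)=\tau(y\,VT_j\Xi).$$

*Proof.* Both sides are continuous in $\Xi$. So we may take $\Xi$ elementary, with entries in the $\mathcal K_{I_a}$. Write $V\Xi=a\xi\eta c$, where $\xi,\eta$ are the entries in places $j,j+1$. Then
$$V\Xi-VT_j\Xi=a\zeta c,\qquad\zeta=\xi\eta-VT(\xi\otimes\eta)\in L^2(M_I).$$
By the definition of $T$, the vector $\zeta$ is orthogonal to $V(K_{I_{j+1}}\otimes K_{I_j})$.

We must show that $\langle\zeta,(cya)^*\rangle=0$. By Lemma 3.3, this number is a limit of numbers
$$\langle\zeta,\ b_0\,\eta'^*\,b_1\,\xi'^*\,b_2\rangle,\qquad b_0,b_1,b_2\in L^\omega(\mathcal B).$$
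These vanish when the $b_i$ are bounded, and hence in general by approximation in $L^p$. $\square$

**Proposition 4.3.** *The bimodules $K_n$ and the operator $T$ form a datum, and $m_p=w_p$ for every $p$.*

*Proof.* The form $\theta(\xi_1,\dots,\xi_4)$ vanishes unless $n_1=n_3$ and $n_2=n_4$. In that case it equals $m_p(\xi_1,\dots,\xi_4)$ for the crossing pairing $p$. So it is cyclically invariant on the $\mathcal K_n$, because $\tau$ is a trace. By continuity in each variable, it is cyclically invariant on all bounded vectors.

Next let $\Xi\in K_{I_1}\otimes K_{I_2}\otimes K_{I_3}$, and let $y=\xi_1\xi_2\xi_3$ with $\xi_a\in\mathcal K_{I_a}$. Lemma 4.2 allows us to exchange any two adjacent legs which are still in their original order. Therefore
$$\tau(y\,VT_1T_2T_1\Xi)=\tau(y\,V\Xi)=\tau(y\,VT_2T_1T_2\Xi).$$
The vectors $y^*$ are total in $V(K_{I_3}\otimes K_{I_2}\otimes K_{I_1})$, and $V$ is isometric. This proves the Yang–Baxter equation.

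Finally, write $\xi_a$ for the factor $\xi_a(e_{\mathbf i^a})$ in (7). Let $\Xi_a$ be the vector produced by the rule for $w_p$ after the positions $k,\dots,a+1$ have been read, with each leg labelled by the indices of its pair. We show by descending induction that
$$m_p=\tau(\xi_1\cdots\xi_a\,V\Xi_a).$$
This is clear for $a=k$. The step from $a$ to $a-1$ is also clear when $a$ is a right end.

Suppose that $a$ is a left end, and that the leg of its partner is in place $j$. The partners of the legs $1,\dots,j-1$ all lie to the left of $\xi_a$. So $j-1$ applications of Lemma 4.2 replace $\Xi_a$ by $T_1\cdots T_{j-1}\Xi_a$. The indices of $\xi_a$ now occur only in $\xi_a$ and in the first leg. By (6) we may apply $E$ to the product of these two, which amounts to applying $\ell_{\bar\xi_a}^*$. The result is $\Xi_{a-1}$.

For $a=0$ we obtain $m_p=w_p$. $\square$

*Proof of Theorem 2.* Let $\Gamma$ be the Gaussian system of this datum. By (5), (7) and Proposition 4.3, the variables $s_\xi(h)$ and $\xi(h)$, for $\xi\in\mathcal K_n$, have the same moments with coefficients in $\mathcal B$. Lemma 1.1 gives an equivariant isomorphism of $\Gamma$ onto a subalgebra $N\subset M$.

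*Surjectivity.* The expectation $E_N$ commutes with $O(\mathcal H)$, hence with all $\alpha_A$. So it preserves each $\mathcal C_I$. We show by induction on $|I|$ that $C_I\subset L^2(N)$, starting from $C_\emptyset=L^2(\mathcal B)$.

The induction hypothesis gives $D_I\subset L^2(N)$. For $\xi\in\mathcal C_I$, the element $\xi-E_N\xi$ is therefore primitive. So it belongs to $K_I\subset L^2(N)$, and must be zero. Proposition 3.2 completes the induction. Thus $L^2(N)$ contains all the vectors $\xi(h)$, and $N=M$.

*Uniqueness.* The definitions of $\mathcal B$, $K_n$ and $T$ involve only the action of $O(\mathcal H)$. So it suffices to check that, applied to a Gaussian system, they return its datum.

The Fock space is spanned by $L^2(\mathcal B)$ and the vectors $\xi_1[e_{\mathbf i^1}]\otimes\dots\otimes\xi_k[e_{\mathbf i^k}]$. These are joint eigenvectors of the diagonal contractions, so
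$$C_I=\bigoplus_{\nu\in P(I)}\mathcal F_\nu .\tag{8}$$
The summands with at least two blocks lie in $D_I$.

On the other hand, $s_\xi(e_I)$ is orthogonal to $\eta'\eta''$ for $\eta'\in\mathcal C_{I'}$ and $\eta''\in\mathcal C_{I''}$, whenever $I',I''$ are nonempty and split $I$. This is clear when $\eta',\eta''$ are products as in Definition 2.5, and follows in general by $L^2$ continuity in each of them separately.

So $K_I$ is the summand with one block, which is the given bimodule. The given $T$ is recovered from the crossing moment in (5). In particular, every conjugacy of Gaussian systems comes from an isomorphism of data.

*The last assertion.* Given an action of $O(\mathcal H)$, identify $\mathcal H$ with $\mathcal H_-\oplus\mathcal H$. Let $W$ be an isometry of $\mathcal H_-\oplus\mathcal H$ onto the summand $\mathcal H$. It is a strong limit of orthogonal operators, so $\alpha_W$ is an embedding of $M$ in itself.

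The range of $\alpha_W$ is that of $\alpha_{WW^*}$, which is the algebra fixed by $O(\mathcal H_-)$. Moreover, $\alpha_W$ carries the given action to the action of $O(\mathcal H)$ on this algebra. Since $O(\mathcal H_-)$ commutes with $O(\mathcal H)$, it acts by automorphisms of the datum. $\square$

*Proof of Theorem 1, continuous case.* By Section 1, the array comes with a continuous action of $O(\mathcal H)$. Embed this action in a Gaussian system by Theorem 2. Then apply Lemma 3.1, and decompose each $f_{I,\pi}$ according to (8). $\square$

**Remark 4.4.** If $M$ is commutative, then $T$ is the flip, and (5) is the Wick formula for conditionally Gaussian tensors. We recover Kallenberg's representation [13] for square-integrable arrays.

Even in this case, the passage to a subgroup in Theorem 2 is necessary. Let $(\gamma_i)$ be independent standard Gaussians, and put $x_{ij}=\gamma_i\gamma_j$. The algebra generated by this array has $C_1=0$. If it were a Gaussian system, $x_{12}$ would be primitive. This is impossible, since $\tau(x_{12}x_{23}x_{31})=1$.

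**Remark 4.5.** For $G=O$ one cannot take $K=K_1$. Let $(x_{ij})$ be a covariant matrix with independent standard Gaussian entries, and let $\xi,\eta\in\mathcal C_1$. Average $\tau(\eta(e_j)x_{ij}\xi(e_i))$ over an $n\times n$ block $X$ disjoint from the diagonal. Hölder's inequality bounds the average by
$$Cn^{-1}\big((\operatorname{Tr}\otimes\tau)|X|^4\big)^{1/4}=O(n^{-1/4}).$$
So $x_{12}$ is primitive in every system containing this matrix.

## 5. Exchangeable arrays

An action of the permutation group lifts to the signed permutation group, with the signs acting trivially. So let $\beta$ be a continuous action of the signed permutation group on $M$. Let $M_{(n)}$ be the algebra fixed by all signed permutations which fix $e_1,\dots,e_n$. By continuity, $\bigcup M_{(n)}$ is dense in $M$.

We first implement the shift by unitaries. Generating exchangeable sequences by conjugation is an idea found in [10]. The permutations below are the generators of Houghton's groups.

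Let $X=\mathbb N\sqcup(\mathbb N\times\mathbb N)$, and let $\Lambda$ be the group of signed permutations of $X$. As $X$ is countable, $\Lambda$ acts on a copy $\widetilde M$ of $M$. The elements of $\widetilde M$ supported in finite subsets of $\mathbb N$ generate an equivariant copy of $M$, which we identify with $M$.

Form the crossed product $\widetilde M\rtimes\Lambda$, with $\Lambda$ discrete and canonical unitaries $\lambda_g$. Let $\mathcal B_0$ be generated by $M$ and the $\lambda_g$ with $g\in\bigcup H_n$. Let $R,\varepsilon\in\mathcal B_0$ correspond to the transposition $(1\,2)$ and to the sign change at $1$. Let $v_k$ correspond to the permutation
$$\cdots\to(k,2)\to(k,1)\to1\to2\to\cdots .$$
On $\mathcal B_0$, conjugation by $v_k$ is the shift endomorphism $\rho$, which does not depend on $k$. For $b\in\mathcal B_0$ and $k\ne l$, we have
$$v_kb=\rho(b)v_k,\qquad v_kv_l=Rv_lv_k,\qquad v_kv_l^*=v_l^*Rv_k .\tag{9}$$
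The second relation is checked on the points $(k,1)$ and $(l,1)$, and the third follows from it.

These relations are linear in each $v_k$, so they survive a central limit. For the general central limit procedure, see [5, 12].

**Lemma 5.1.** *There is a tracial von Neumann algebra $N\supset\mathcal B_0$, with a continuous action $\alpha$ of $O(\mathcal H_-\oplus\mathcal H)$ fixing $\mathcal B_0$, and there are linear covariant families $c^a(h)\in L^\omega(N)$, $a\in\mathbb N$, with the following properties. Write $c_i^a=c^a(e_i)$.*

1. *The $*$-polynomials in the $c^a(h)$ over $\mathcal B_0$ are dense in $L^2(N)$, and the bound (1) holds.*
2. *For $b\in\mathcal B_0$, $i\neq j$ and all $a,a'$,*
$$c_i^ab=\rho(b)c_i^a,\qquad c_i^ac_j^{a'}=Rc_j^{a'}c_i^a,\qquad c_i^ac_j^{a'*}=c_j^{a'*}Rc_i^a .$$
3. *As $a\to\infty$, both $c_1^ac_1^{a*}$ and $c_1^{a*}c_1^a$ tend weakly to $1$.*

*Proof.* Consider a moment $\tau(b_0v_{k_1}^{\epsilon_1}b_1\cdots v_{k_m}^{\epsilon_m}b_m)$, with $\epsilon_s\in\{1,*\}$ and $b_s\in\mathcal B_0$. It depends on $\mathbf k$ only through $p=\ker\mathbf k$, because permutations of the rays $\{k\}\times\mathbb N$ commute with $\mathcal B_0$. Call it $t_p$. We have $|t_p|\le\prod\|b_s\|$. Also $t_p=0$ if $p$ has a singleton, since the corresponding ray is then shifted.

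On the free $*$-algebra over $\mathcal B_0$ with generators $c^a(h)$, linear in $h$, define
$$\tau\big(b_0c^{a_1}(h_1)^{\epsilon_1}b_1\cdots c^{a_m}(h_m)^{\epsilon_m}b_m\big)=\sum_{p\in P_2(m)}t_p\prod_{\{s,s'\}\in p}\delta_{a_sa_{s'}}\langle h_s,h_{s'}\rangle .\tag{10}$$
Let $h$ range over a finite orthonormal set. Replace each $c^a(h)$ by $q^{-1/2}\sum_{k\in F(a,h)}v_k$, where the sets $F(a,h)$ are disjoint and have $q$ elements. As $q\to\infty$ only pairings contribute, and the moments converge to (10).

So (10) is a tracial state. It is orthogonally invariant, continuous in the $h_s$, and satisfies (1) for the real and imaginary parts of the generators. Lemma 1.1 provides $N$ and the action.

By (9), the approximants satisfy the relations in part 2 exactly. Hence the relations hold in the limit. Finally, (10) shows that $(c_1^ac_1^{a*}-1)_a$ and $(c_1^{a*}c_1^a-1)_a$ are orthogonal sequences of constant norm. $\square$

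**Proposition 5.2.** *There are unitaries $u_i\in N$ such that*
$$u_ib=\rho(b)u_i\quad(b\in\mathcal B_0),\qquad u_iu_j=Ru_ju_i\quad(i\ne j).\tag{11}$$
*Moreover, $\alpha_gu_i=\pm u_j$ whenever $ge_i=\pm e_j$.*

*Proof.* Let $\mathcal L\subset M_2(\mathbb C)\otimes N$ be the von Neumann algebra generated by the diagonal matrix units $p_1,p_2$ and the self-adjoint elements
$$X_a=\begin{pmatrix}0&c_1^a\\c_1^{a*}&0\end{pmatrix}.$$
A central projection of $\mathcal L$ has the form $\operatorname{diag}(z_1,z_2)$, with $z_1c_1^a=c_1^az_2$. Therefore
$$\tau(z_1c_1^ac_1^{a*})=\tau(z_2c_1^{a*}c_1^a).$$
Letting $a\to\infty$ gives $\tau(z_1)=\tau(z_2)$. So $p_1$ and $p_2$ have the same center-valued trace, and are equivalent in $\mathcal L$. The upper right corner of $\mathcal L$ therefore contains a unitary $u_1$ of $N$.

By Lemma 1.1, polynomials in $p_1,p_2$ and the $X_a$ are dense in $L^2(\mathcal L)$. Hence $u_1$ is an $L^2$ limit of linear combinations of words $c_1^ad_1$, where $d_1$ is a product of elements $c_1^{a'*}c_1^{a''}$. Define $u_i$ by replacing $e_1$ with $e_i$. The last assertion is then clear.

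By part 2 of Lemma 5.1, such a product $d_i$ commutes with $\mathcal B_0$. It also commutes with $c_j^a$ and its adjoint for $j\ne i$, since
$$c_j^a\,c_i^{a'*}c_i^{a''}=c_i^{a'*}R\,c_j^ac_i^{a''}=c_i^{a'*}c_i^{a''}\,c_j^a .$$
So any two words $c_i^ad_i$ and $c_j^{a'}d'_j$ satisfy the relations (11). These relations pass to linear combinations, and then to limits, because multiplication $L^2\times L^2\to L^1$ is continuous. $\square$

*Proof of Theorem 3.* Tensor $N$ with the algebra of a classical isonormal Gaussian process $\gamma(h)$ on $\mathcal H_-\oplus\mathcal H$, and keep the notation $N,\alpha$. Replace $u_i$ by $\varepsilon u_i$ on the event $\gamma(e_i)<0$. The relations (11) still hold, since $\varepsilon$ commutes with $\rho(\mathcal B_0)$ and $R\varepsilon R=\rho(\varepsilon)$. The sign change of $e_i$ now sends $u_i$ to $-\varepsilon u_i$, and fixes the other $u_j$.

Put $U_n=u_1\cdots u_n$. By (11), the transposition $(j\ j{+}1)$ sends $U_n$ to $\rho^{j-1}(R)U_n$, and the sign change at $j$ sends it to $-\rho^{j-1}(\varepsilon)U_n$. These elements generate $H_n$, so
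$$\alpha_g(U_n)=\pm\lambda_g^{-1}U_n\qquad(g\in H_n).$$
Hence the trace-preserving homomorphisms
$$\Theta_n:M_{(n)}\to N,\qquad\Theta_n(y)=U_n^*\,y\,U_n$$
satisfy $\alpha_g\Theta_n=\Theta_n\beta_g$ for $g\in H_n$.

They are also compatible. Let $y\in M_{(n)}$, and let $g\in S_{n+1}$ be the cycle $j\mapsto j+1$, so that $\beta_gy=\rho(y)$. Since $u_1^*\rho(y)u_1=y$, we have
$$\alpha_g\Theta_{n+1}(y)=\Theta_{n+1}(\rho(y))=(u_2\cdots u_{n+1})^*\,y\,(u_2\cdots u_{n+1})=\alpha_g\Theta_n(y).$$
So the $\Theta_n$ extend to an embedding $M\to N$. It is equivariant for $\bigcup H_n$, and by continuity for all signed permutations.

By Theorem 2, the action of $O(\mathcal H)$ on $N$ is a Gaussian system. Each generator $c^a(h)$ or $\gamma(h)$ is the sum of an element of $\mathcal C_\emptyset$ and an element $\xi(h')$ with $\xi\in\mathcal C_1$. By Lemma 4.1, the space $\mathcal K_n$ is orthogonal to all $*$-polynomials in these generators when $n\ge2$. These polynomials are dense, so $K=K_1$. $\square$

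*Proof of Theorem 1, discrete case.* Embed the array in a Gaussian system by Theorem 3. For $\pi\in P(d)$ with $r$ blocks, let $F_\pi$ be the entry whose index has kernel $\pi$ and takes the values $1,\dots,r$ in order of appearance.

This entry is fixed by all permutations of the indices larger than $r$. Since $P_{[r]}$ is a weak limit of such permutations, $F_\pi$ lies in the range of $E_{[r]}$. That range is the Fock space over $K_1\otimes\mathbb C^r$, which is the $L^2$ space of the algebra generated by $\mathcal B$ and the variables $s_\xi(e_1),\dots,s_\xi(e_r)$. The formula for $x_{\mathbf i}$ and the parity conditions now follow from (3). $\square$

## 6. Concluding remarks

The two cases of Theorem 1 differ in strength. For rotations the construction is canonical, and Theorem 2 gives an isomorphism. For permutations we obtain an embedding and make no uniqueness claim. In both cases our base algebra contains a copy of the algebra being described, so it is in general much larger than the tail algebra used in the theorems of [8, 16]. It would be interesting to know when it can be chosen abelian or hyperfinite.

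Our results concern traces, whereas [2] allows faithful normal states. Traciality is used essentially in Lemmas 4.1 and 4.2. We expect an extension in which bimodules are replaced by the Tomita correspondences of [17], but we have not proved it.

The orthogonal easy quantum groups contain $S_n$, and $O_n^*$ and $O_n^+$ contain $O_n$. So Theorem 1 applies to arrays invariant under any of them. A natural next problem is to express each additional quantum symmetry as a condition on the datum.

Finally, Lemma 3.3 uses infinitely many auxiliary coordinates. A version of Theorem 2 for finite arrays, with error bounds, would require a quantitative form of that lemma.
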